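\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Mod}{Mod}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Metric doubling measures and moduli of annuli]{Metric doubling measures and moduli of annuli on metric manifolds}
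\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a doubling, linearly locally contractible closed $n$-manifold is quasisymmetric to an Ahlfors $n$-regular space if and only if it carries a weak metric doubling measure of dimension $n$. This answers a question of Lohvansuu, Rajala and Rasimus. In fact no measure needs to be given: it is enough that the combinatorial $n$-moduli of annuli stay uniformly bounded along some sequence of covers.
\end{abstract}
\maketitle

\section{Introduction}

Metric spaces $(X,d)$ and $(Y,d')$ are \emph{quasisymmetrically equivalent} if there are homeomorphisms $f\colon X\to Y$ and $\eta\colon[0,\infty)\to[0,\infty)$ with
$$
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)\qquad\text{whenever }x\ne z.
$$
A space equivalent to $\Ss^2$ is called a \emph{quasisphere}. Bonk and Kleiner \cite[Theorem 1.1]{BK} proved that every Ahlfors $2$-regular, linearly locally connected metric two-sphere is a quasisphere. Lohvansuu, Rajala and Rasimus replaced regularity by a one-sided version of the metric doubling condition of David and Semmes \cite{DS}. The definitions are collected in Section \ref{sec:prel}.

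\begin{theorem}[\cite{LRR}, Theorem 1.2]\label{LRRthm}
The quasispheres are exactly the linearly locally connected metric two-spheres that admit a weak metric doubling measure of dimension $2$.
\end{theorem}

This has since been extended to finitely connected planar surfaces \cite{RR}, and it has a quasiconformal counterpart \cite{RRR}. Other characterizations of quasispheres use combinatorial modulus \cite[Theorem 11.1]{BK}, following Cannon \cite{Ca}, or conformal modulus and smooth approximation \cite{Nt}. All these results concern surfaces.

Theorem \ref{LRRthm} is proved by constructing a $2$-regular metric and then applying the Bonk--Kleiner theorem. The second step fails in higher dimensions \cite{Se2}. Question 6.3 of \cite{LRR} asks whether the first step can be carried out on linearly locally contractible $n$-spheres. We show that it can, on every closed manifold, and starting from much less than a weak metric doubling measure. Below, $q_\mu$ is the $\mu$-length of \cite{LRR} in dimension $n$.

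\begin{theorem}\label{mainthm}
Let $n\ge2$, and let $X$ be a doubling, linearly locally contractible metric space homeomorphic to a closed connected $n$-manifold. The following are quantitatively equivalent.
\begin{itemize}
\item[(i)] $X$ is quasisymmetrically equivalent to an Ahlfors $n$-regular space.
\item[(ii)] $X$ carries a weak metric doubling measure of dimension $n$.
\item[(iii)] There is $C$ such that every ball $B$ admits a Borel measure $\mu_B$ with $\mu_B(X)\le C$ and $q_{\mu_B}(B,X\setminus2B)\ge1$.
\item[(iv)] There are $C$ and finite closed covers $\cU_j$ of $X$, with mesh tending to zero, such that every ball $B$ satisfies
$$
\limsup_{j\to\infty}\md_n(B,X\setminus2B;\cU_j)\le C.
$$
\end{itemize}
Moreover, every weak metric doubling measure of dimension $n$ on $X$ is a metric doubling measure.
\end{theorem}

A space carrying a doubling measure is doubling, so (ii)$\Rightarrow$(i) answers the question as posed. The measures in (iii) need not be doubling or related to each other. The covers in (iv) need not have bounded overlap or consist of round sets. The manifold need not be orientable or triangulable.

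\begin{corollary}\label{cor}
\textup{(a)} A metric two-sphere is a quasisphere if and only if it is doubling, linearly locally connected, and satisfies \textup{(iii)} or \textup{(iv)}.

\textup{(b)} Suppose that $X$ is as in Theorem \ref{mainthm} and admits a uniformly quasi-M\"obius group action that is cocompact on distinct triples. Then $X$ is quasisymmetrically equivalent to $\Ss^n$ if and only if it satisfies \textup{(iv)}.
\end{corollary}

Part (a) is close to \cite[Theorem 11.1]{BK}, and the main new content of Theorem \ref{mainthm} is (iv)$\Rightarrow$(i) for $n\ge3$, where neither circle packings nor classical uniformization are available. Part (b) is a higher-dimensional analogue of the modulus criteria for hyperbolic groups with two-sphere boundary in \cite{CS}, \cite{BoK}; see also the preprint \cite{OA} on Cannon's conjecture.

In general spaces, combinatorial modulus yields regular metrics of every dimension above a critical exponent \cite{CP}. Kleiner \cite[Conjecture 7.5]{Kl} conjectured that the critical exponent itself is attained by self-similar spaces with the combinatorial Loewner property. This is false \cite{AE}, even for the Sierpi\'nski carpet according to the preprint \cite{CJQ}. Condition (iv) is a weak form of the upper bound in that property. Thus attainment does hold, without self-similarity, on linearly locally contractible manifolds when the exponent equals the dimension.

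To prove Theorem \ref{mainthm} we build a metric doubling measure as a weighted sum of energy measures of discrete $n$-harmonic functions. The link between such measures and attainment was studied by Murugan and Shimizu \cite{MS}. Topology lets us complete each of our functions locally to a map into $\R^n$ with image of definite volume. A density argument in $\R^n$ then shows that, near a definite part of the energy, the map collapses no paths at most scales. The remaining scales can be repaired at bounded cost. Maps with large image were used on regular spaces by Semmes \cite{Se1} and by Bonk and Kleiner \cite{BK2}.

\section{Preliminaries}\label{sec:prel}

Throughout, $X$ is a closed connected topological $n$-manifold with a compatible metric $d$, scaled so that $\diam X=1$. Balls are open and come with a center and a radius, and $aB(x,r)=B(x,ar)$. We call $X$ \emph{doubling} if each ball $B$ is covered by $D$ balls of half its radius, with $D$ independent of $B$. It is \emph{linearly locally contractible} if, for some $\la\ge1$, each ball $B$ of radius less than $1/\la$ is contractible in $\la B$. In this case
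\begin{equation}\label{curve}
\text{any }x,y\in X\text{ are joined by a curve in }\overline B(x,2\la d(x,y)).
\end{equation}
For two-spheres, linear local contractibility is equivalent to linear local connectedness \cite{BK}, and it may be taken as the definition here. Both it and the doubling property are quasisymmetrically invariant.

A finite nonzero Borel measure $\mu$ is \emph{doubling} if $\mu(2B)\le C\mu(B)$ for all balls. A space is \emph{Ahlfors $n$-regular} if it has a measure for which $\mu(B(x,r))$ is comparable to $r^n$ for all $r$ up to the diameter.

Write $B_{xy}=B(x,d(x,y))\cup B(y,d(x,y))$. For a Borel measure $\mu$ and sets $E,F\subset X$, let
$$
q_\mu^\delta(E,F)=\inf\sum_{i=1}^m\mu(B_{x_{i-1}x_i})^{1/n},\qquad q_\mu(E,F)=\lim_{\delta\to0}q^\delta_\mu(E,F).
$$
The infimum is over \emph{$\delta$-chains} from $E$ to $F$, that is, sequences with $x_0\in E$, $x_m\in F$ and $d(x_{i-1},x_i)\le\delta$. It increases as $\delta$ decreases, and $\inf\emptyset=\infty$.

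\begin{definition}
Let $\mu$ be doubling. It is a \emph{weak metric doubling measure of dimension $n$} if $\mu(B_{xy})^{1/n}\le Cq_\mu(x,y)$ for all $x,y$. It is a \emph{metric doubling measure of dimension $n$} if $\mu(B_{xy})^{1/n}$ is comparable to a metric $q(x,y)$.
\end{definition}

We use the following standard facts; see \cite[Chapter 14]{He} and the proof of \cite[Corollary 3.3]{LRR}. For a metric doubling measure, the identity $(X,d)\to(X,q)$ is quasisymmetric and $(X,q)$ is $n$-regular. Conversely, the pullback of an $n$-regular measure by a quasisymmetric homeomorphism is a metric doubling measure.

Let $\cU$ be a finite cover of $X$ by nonempty closed sets. Its \emph{mesh} is the largest diameter of a member. We set $\md_n(E,F;\cU)=\inf\sum_U\rho(U)^n$, the infimum being over $\rho\colon\cU\to[0,\infty)$ such that $\sum_i\rho(U_i)\ge1$ whenever consecutive sets in $E,U_1,\dots,U_l,F$ intersect. For $u\colon X\to\R$ put
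$$
\cE_\cU(u;A)=\sum_{U\cap A\ne\emptyset}(\osc_Uu)^n,\qquad\cE_\cU(u)=\cE_\cU(u;X).
$$
A \emph{cutoff} for a ball $B$ is a continuous function $X\to[0,1]$ that equals $1$ on $B$ and $0$ outside $2B$.

The \emph{data} are $n$, $D$, $\la$ and the constants in whichever of (i)--(iv) is assumed. The symbols $C$, $\lesssim$, $\approx$ and the word ``bounded'' refer to constants depending only on the data. A \emph{dyadic} number is an integer power of $2$, and a \emph{$t$-net} is a maximal set with mutual distances at least $t$.

\vskip5pt
For small dyadic $\delta$, fix a $\delta$-net $V$ and join distinct $v,w\in V$ by an edge, written $v\sim w$, if $d(v,w)\le2\delta$. This graph is connected and has bounded degree. A \emph{path} is a simple path in the graph, identified with its vertex set. Diameters always refer to $d$. We often use that a path meeting $B(x,a)$ and $X\setminus B(x,b)$, where $b>a+4\delta$, has a subpath in $B(x,b)\setminus B(x,a)$ of diameter at least $b-a-4\delta$.

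For a measure $\nu$ on $V$ let
$$
\ell_\nu(\gamma)=\sum_{v\in\gamma}\nu(v)^{1/n},
$$
and let $d_\nu(v,w)$ be the least value of $\ell_\nu$ on paths from $v$ to $w$. The \emph{modulus} $\Mod\Gamma$ of a path family is the least total mass of an \emph{admissible} measure, meaning one with $\ell_\nu\ge1$ on $\Gamma$. Modulus is subadditive. We write $\Mod(E,F)$ for the modulus of all paths meeting both $E$ and $F$.

For $u\colon V\to\R$ define the measure $\nu_u$ and the function $|\nabla u|$ by
$$
\nu_u(v)=|\nabla u|(v)^n=\sum_{w\sim v}|u(v)-u(w)|^n.
$$
Then $\osc_\gamma u\le\ell_{\nu_u}(\gamma)$. We extend $u$ continuously to $X$ by a partition of unity subordinate to the balls $B(v,\delta)$. The \emph{cells} $U_v=\overline B(v,\delta)$ cover $X$, and
\begin{equation}\label{cell}
|u-u(v)|\le|\nabla u|(v)\quad\text{on }U_v.
\end{equation}

\section{Proof of Theorem \ref{mainthm}}

We deduce the theorem from the following proposition, whose proof occupies Sections \ref{sec:top}--\ref{sec:proof}.

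\begin{proposition}\label{estimate}
Let $X$ be as in Theorem \ref{mainthm} and assume \textup{(iv)}. There is $C$, depending only on the data, such that the following hold for every dyadic $\delta<1/C$.
\begin{itemize}
\item[(a)] For every measure $\nu$ on $V$ and all distinct $v,w\in V$,
$$
d_\nu(v,w)\le C\sum_{\substack{t\text{ dyadic}\\ \delta\le t\le Cd(v,w)}}\big(\nu(B(v,t))^{1/n}+\nu(B(w,t))^{1/n}\big).
$$
\item[(b)] There is a probability measure $\nu$ on $V$ such that $\nu(2B)\le C\nu(B)$ for all balls of radius at least $C\delta$, and
$$
\nu(B(v,d(v,w)))^{1/n}\le Cd_\nu(v,w)\quad\text{if }d(v,w)\ge C\delta.
$$
\end{itemize}
\end{proposition}

If $\nu$ is doubling on balls of radius at least $C\delta$, then connectedness of $X$ gives $\nu(B(x,t))\lesssim(t/r)^a\nu(B(x,r))$ for $\delta\le t\le r\le1$, with $a>0$ depending on the doubling constant; compare \cite[13.1]{He}. So (a) implies, for such $\nu$,
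\begin{equation}\label{upper}
d_\nu(v,w)\lesssim\nu(B(v,d(v,w)))^{1/n}\quad\text{if }d(v,w)\ge C\delta.
\end{equation}
To a Borel measure $\mu$ we associate the measure $\mu^\delta(v)=\mu(B(v,4\delta))$ on $V$. Then $\mu^\delta(V)\lesssim\mu(X)$. If $x\in U_v$ and $y\in U_w$, adding $x$ and $y$ to a path from $v$ to $w$ gives a $2\delta$-chain, and so
\begin{equation}\label{compare}
q_\mu^{2\delta}(x,y)\le2d_{\mu^\delta}(v,w).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(i)$\Rightarrow$(ii). By (i) there is a metric doubling measure, and the triangle inequality shows that it is a weak one.

(ii)$\Rightarrow$(iii). Let $B$ have radius $r$. By the compactness lemma \cite[Lemma 4.1]{LRR}, valid in every compact connected space and every dimension, there is $\delta\in(0,r/2)$ such that $q^\delta_\mu(y,z)\gtrsim\mu(B_{yz})^{1/n}$ whenever $d(y,z)\ge r$. Stop a $\delta$-chain from $y\in B$ at its first point $z$ outside $2B$. The sets $B_{x_{i-1}x_i}$ of the stopped chain lie in $3B$, and $\mu(B_{yz})\gtrsim\mu(B)$. Thus $\mu_B=C\mu|_{3B}/\mu(B)$ works.

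(iii)$\Rightarrow$(iv). Let $\cU_j$ be the cover by cells with $\delta=2^{-j}$. For large $j$ we have $q_{\mu_B}^{2\delta}(B,X\setminus2B)\ge1/2$. By \eqref{compare} we can then use the weight $\rho(U_v)=4\mu_B^\delta(v)^{1/n}$.

(iv)$\Rightarrow$(i). Let $\nu_\delta$ be the measure of Proposition \ref{estimate}(b). Along a subsequence, $\nu_\delta$ converges weakly to a probability measure $\mu$. For each ball $B$,
$$
\mu(B)\le\liminf\nu_\delta(B)\le\limsup\nu_\delta(B)\lesssim\limsup\nu_\delta(\tfrac14B)\le\mu(\tfrac12B).
$$
In particular $\mu$ is doubling. Choose a vertex $x_\delta\in B(x,\delta)$ for each $x\in X$. Set $q(x,x)=0$ and $q(x,y)=\limsup d_{\nu_\delta}(x_\delta,y_\delta)$ for $x\ne y$. This function is symmetric and satisfies the triangle inequality. By (b) and \eqref{upper}, $q(x,y)\approx\mu(B_{xy})^{1/n}$. Hence $\mu$ is a metric doubling measure, and (i) follows.

Finally, let $\mu$ be any weak metric doubling measure of dimension $n$. Then (iv) holds, and $\mu^\delta(B)\approx\mu(B)$ for balls of radius at least $2\delta$. Combining \eqref{upper} with \eqref{compare} and letting $\delta\to0$ gives $q_\mu(x,y)\lesssim\mu(B_{xy})^{1/n}$. Thus $q_\mu$ is a metric comparable to $\mu(B_{xy})^{1/n}$.
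\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both parts the conditions are necessary, because $\Ss^n$ is $n$-regular. For sufficiency, Theorem \ref{mainthm} lets us assume that $X$ is $n$-regular, since the other hypotheses are quasisymmetrically invariant. Now (a) follows from \cite[Theorem 1.1]{BK}. Part (b) follows from \cite[Theorem 1.1]{BK2}: on a compact $n$-regular space of topological dimension $n$, a uniformly quasi-M\"obius action that is cocompact on triples is quasisymmetrically conjugate to a M\"obius action on $\Ss^n$.
\end{proof}

\section{Separating sets and maps to $\R^n$}\label{sec:top}

In this section $\beta$ is a curve from $x$ to $y$, the function $h\colon X\to(0,1]$ is $1$-Lipschitz, and
$$
T=\{z\in X:\dist(z,\beta)\le h(z)\}.
$$
We first prove a quantitative form of the classical fact that a set separating an $n$-manifold has dimension at least $n-1$.

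\begin{lemma}\label{cover}
There is $\e_0=\e_0(n,\la)\in(0,1/2)$ with the following property. Let $S$ be a closed set that separates $x$ from $y$ and misses $B(x,h(x))\cup B(y,h(y))$. Let $A_1,\dots,A_m$ be closed sets covering $T$, with $\diam A_i\le\e_0h(z)$ for all $z\in A_i$. Then some point of $S\cap T$ lies in $n$ of the sets $A_i$.
\end{lemma}

\begin{proof}
Suppose not. By compactness there is $0<\eta<\e_0\min h$ such that any subset of $T$ of diameter less than $\eta$, at distance less than $\eta$ from $S$, meets at most $n-1$ of the $A_i$.

We use singular chains modulo $2$. An $n$-chain $c$ defines a class $\deg_zc\in H_n(X,X\setminus\{z\})=\Z_2$ at each point $z$ off the support of $\partial c$, and $\deg_zc$ is locally constant there. Represent the fundamental class of $X$ by a cycle whose simplices have diameter less than $\eta$. Let $c$ be the sum of the simplices that meet the $x$-component of $X\setminus S$. Then $\partial c$ lies within $\eta$ of $S$, and $\deg_xc=1$, $\deg_yc=0$. Write $\partial c=\zeta_1+\zeta_2$, where $\zeta_1$ consists of the simplices contained in $T$.

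Let $\mathcal K$ consist of the simplices of $\zeta_1$ and all their iterated faces. Label each vertex $a$ of $\mathcal K$ by an index $i$ with $a\in A_i$. A simplex of $\mathcal K$ has at most $n-1$ different labels. For each set $I$ that is the set of labels of a simplex, we choose inductively an $(|I|-1)$-chain $g(I)$ such that $g(\{i\})$ is a point of $A_i$ and
$$
\partial g(I)=\sum_{i\in I}g(I\setminus\{i\})\quad\text{for }|I|\ge2.
$$
Put $\Phi\sigma=g(I)$ if the vertices of $\sigma$ have distinct labels forming $I$, and $\Phi\sigma=0$ otherwise. This is a chain map, and it vanishes in dimension $n-1$. Again inductively, choose chains $H\sigma$ for $\sigma\in\mathcal K$ with
$$
\partial H\sigma=\sigma+\Phi\sigma+H\partial\sigma.
$$
Each step of these two inductions asks us to fill a reduced cycle lying in a small ball $B$, which we do in $\la B$. There are at most $n$ steps in each, and $h$ varies by at most a factor $2$ on the sets involved if $\e_0$ is small. So we can arrange that $\Phi\sigma$ and $H\sigma$ lie in $B(a,C\e_0h(a))$ for every point $a$ of $\sigma$, where $C=C(n,\la)$.

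Let $c'=c+H\zeta_1$. A point $a$ within $\eta$ of $S$ has $d(a,x)\ge h(x)/2$, and hence $h(a)\le3d(a,x)$. The same holds for $y$. For small $\e_0$, the chain $H\zeta_1$ therefore misses $x$ and $y$, so $\deg_xc'=1$ and $\deg_yc'=0$. On the other hand,
$$
\partial c'=\zeta_2+H\partial\zeta_1,\qquad\partial\zeta_1=\partial\zeta_2.
$$
Every simplex of $\zeta_2$ contains a point $z$ with $\dist(z,\beta)>h(z)$. So $\partial c'$ misses $\beta$ if $\e_0$ is small. Then $\deg_zc'$ is constant along $\beta$, a contradiction.
\end{proof}

Put $\e_1=\e_0/8$, and write $|A|$ for the Lebesgue measure of $A\subset\R^n$.

\begin{lemma}\label{volume}
Let $B_i=B(z_i,r_i)$, $1\le i\le m$, cover $T$, with $r_i\le\e_1h(z_i)$, and let $\ph_i$ be a cutoff for $B_i$. Let $u$ be continuous, with $u\le a$ on $B(x,h(x))$ and $u\ge b$ on $B(y,h(y))$. Then
\begin{equation}\label{vol}
b-a\le\sum_I\Big|(u,\ph_I)\Big(T\cap\bigcap_{i\in I}2B_i\Big)\Big|,
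\end{equation}
where $I$ runs over sets of $n-1$ indices and $\ph_I=(\ph_i)_{i\in I}$. If moreover each $2B_i$ meets at most $M$ of the others, and $\cU$ is a finite closed cover with $\cE_\cU(\ph_i)\le M$ for all $i$, then
\begin{equation}\label{chain}
b-a\le C(n,M)\sum_i\cE_\cU(u;2B_i)^{1/n}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $a<b$. Given $t\in(a,b)$ and $\tau\in(0,1)^m$, Lemma \ref{cover} applies to $S=\{u=t\}$ and
$$
A_i=\{\ph_i\ge\tau_i\}\cap\bigcap_{j<i}\{\ph_j\le\tau_j\}\subset2B_i.
$$
It gives a point of $S\cap T\cap A_{i_1}\cap\dots\cap A_{i_n}$ with $i_1<\dots<i_n$. At this point $\ph_{i_k}=\tau_{i_k}$ for $k<n$. So for some $I$, the point $(t,\tau_I)$ lies in the corresponding image in \eqref{vol}. Integrating over $(t,\tau)$ proves \eqref{vol}.

The image of $U\in\cU$ under $(u,\ph_I)$ has measure at most $\osc_Uu\prod_{i\in I}\osc_U\ph_i$. By H\"older's inequality, the $I$-th term in \eqref{vol} is at most $M^{1-1/n}\cE_\cU(u;2B_i)^{1/n}$ for any $i\in I$. Each index occurs in at most $C(n,M)$ nonzero terms.
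\end{proof}

\section{Modulus estimates in the graph}

In Sections 5--7 we assume (iv), and $\delta$ is a fixed small dyadic number. We begin by transferring (iv) to the graph.

\begin{lemma}\label{transfer}
Every ball $B$ satisfies $\Mod(B,X\setminus2B)\lesssim1$.
\end{lemma}

\begin{proof}
We first claim that for every ball $B$ and all large $j$ there is a continuous $u\colon X\to[0,1]$ with $u=1$ on $\frac54B$, $u=0$ outside $\frac74B$, and $\cE_{\cU_j}(u)\lesssim1$.

Let $r$ be the radius of $B$. By covering $\frac54B$ and taking a maximum of boundedly many functions, it suffices to find a function of bounded energy equal to $1$ on $E=\overline B(z,r/8)$ and to $0$ on $F=X\setminus B(z,r/2)$. We may assume $F\ne\emptyset$. For large $j$, (iv) applied to $B(z,r/4)$ gives a weight $\rho$ for $\md_n(E,F;\cU_j)$ with $\sum\rho^n\lesssim1$. Add $E$ and $F$ to the cover, with weight zero. Choose $\eta>0$ so that disjoint members have disjoint $\eta$-neighborhoods. Let $g(x)$ be the minimum of $1$ and of the sums $\sum\rho(U_i)$ over sequences $E=U_0,\dots,U_l$ of consecutively intersecting members with $\dist(x,U_l)<\eta$. The oscillation of $g$ on the $\eta$-neighborhood of any member $U$ is at most $\rho(U)$. Also $g=0$ on the $\eta$-neighborhood of $E$, and $g=1$ on that of $F$. If $(\psi_k)$ is a partition of unity subordinate to balls $B(x_k,\eta)$, then $1-\sum g(x_k)\psi_k$ has the required properties. This proves the claim.

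If $r<4\delta$, the lemma follows by using counting measure on $V\cap B$. Otherwise, let $B_i$ be the balls of radius $\e_1\delta$ centered on an $\e_1\delta$-net. Fix $j$ so large that $\cU_j$ has mesh at most $\delta$ and the claim holds for $B$ and for all $B_i$. Let $u$ be the function for $B$. Given a path $\gamma$ from $X\setminus2B$ to $B$, join its consecutive vertices using \eqref{curve}. Apply \eqref{chain} to the resulting curve, with $h\equiv\delta$ and the balls $B_i$ that meet $T$. This gives
$$
1\lesssim\sum_{v\in\gamma}\cE_{\cU_j}(u;B(v,6\la\delta))^{1/n}.
$$
Hence $\nu(v)=C\cE_{\cU_j}(u;B(v,6\la\delta))$ is admissible. Its mass is bounded, since each member of $\cU_j$ meets boundedly many of the balls $B(v,6\la\delta)$.
\end{proof}

Let $\nu$ be admissible as in the lemma. The function equal to $1$ on $V\cap B$ and to $(1-d_\nu(V\cap B,\cdot))_+$ elsewhere on $V$ vanishes outside $2B$. It changes by at most $\nu(v)^{1/n}+\nu(w)^{1/n}$ along an edge $vw$. Covering by smaller balls and taking a maximum, we obtain for every ball $B$ a function $\ph\colon V\to[0,1]$ with
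\begin{equation}\label{cut}
\ph=1\text{ on }\tfrac32B,\qquad\ph=0\text{ outside }\tfrac74B,\qquad\nu_\ph(V)\lesssim1.
\end{equation}
If $r\ge\delta$, the gradients of these functions for the balls $B(x,8^ir)$, $i\ge0$, have disjoint supports. Averaging them gives
\begin{equation}\label{log}
\Mod(B(x,r),X\setminus B(x,R))\lesssim\big(\log(R/r)\big)^{1-n},\qquad\delta\le r\le R/2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{estimate}\textup{(a)}]
Let $\cU$ be the cover by cells. Every ball has a cutoff of bounded $\cU$-energy. For radius at least $4\delta$ this follows from \eqref{cell} and \eqref{cut}, and for smaller balls any cutoff will do.

Join $v$ to $w$ as in \eqref{curve}, and put
$$
h(z)=\max\big\{\delta,\min\{d(z,v),d(z,w),d(v,w)\}\big\}.
$$
Cover $T$ by finitely many balls $B_i=B(z_i,\e_1h(z_i))$, $z_i\in T$, such that the balls $\frac15B_i$ are disjoint. Each $2B_i$ meets boundedly many others. For dyadic $t$, the balls $2B_i$ with $t\le h(z_i)<2t$ lie in $B(v,Ct)\cup B(w,Ct)$, and there are boundedly many of them.

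Let $u=d_\nu(v,\cdot)$. Then $\nu_u(z)\lesssim\nu(B(z,3\delta))$ for $z\in V$, and $u(v)=\nu(v)^{1/n}$. By \eqref{cell} we can apply \eqref{chain} with $a=u(v)+|\nabla u|(v)$ and $b=u(w)-|\nabla u|(w)$. Grouping the terms according to $t$ gives (a).
\end{proof}

A Loewner estimate follows by the argument of Heinonen and Koskela \cite{HK}.

\begin{lemma}\label{loewner}
If $E,F\subset B(x,Mt)$ are paths of diameter at least $t\ge\delta$, then $\Mod(E,F)\ge c$, where $c>0$ depends only on $M$ and the data.
\end{lemma}

\begin{proof}
Let $\nu$ be admissible, with mass $m>0$. Some $v\in E$ satisfies $\nu(B(v,s))\le12ms/t$ for all $s\ge\delta$. Otherwise there are disjoint balls $B_i$ of radii $s_i\ge\delta$ violating this bound, such that the $5B_i$ cover $E$. This would give $t\le\sum(10s_i+2\delta)\le12\sum s_i<t$. Choose $w\in F$ in the same way. If $v=w$ then $m\ge1$. If not, Proposition \ref{estimate}(a) gives $1\le d_\nu(v,w)\le C(M)m^{1/n}$.
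\end{proof}

\section{Potentials of annuli}

For each dyadic $r\in[100\delta,1/8]$ fix an $r/10$-net $Z_r$. Let $\cP$ be the finite family of balls $P=B(z_P,r_P)$ with $r_P$ in this range and $z_P\in Z_{r_P}$.

Given $P\in\cP$, let $E_P$ be the union of the paths of diameter at most $r_P/8$ that meet $\frac98P$. Define $F_P$ in the same way, with $X\setminus\frac{15}8P$ in place of $\frac98P$. Both sets are nonempty, $E_P\subset\frac54P$, and $F_P$ misses $\frac74P$. Their components in the graph have diameter greater than $r_P/8-2\delta>r_P/10$. Let $u_P\colon V\to[0,1]$ minimize $\nu_u(V)$ subject to $u=1$ on $E_P$ and $u=0$ on $F_P$, and write $\nu_P=\nu_{u_P}$. The extension of $u_P$ is a cutoff for $P$, and
\begin{equation}\label{mass}
\nu_P(V)=\nu_P(2P)\approx1.
\end{equation}
The upper bound comes from \eqref{cut}. The lower bound comes from Lemma \ref{loewner}, applied to paths in $P$ and in $3P\setminus2P$.

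Fix $P$ for the rest of this section, and write $u=u_P$ and $\omega(x,t)=\osc_{V\cap B(x,t)}u$. We need versions of the maximum principle, the Caccioppoli inequality and H\"older continuity.

\begin{lemma}\label{potential}
There is a dyadic $\theta<1$, depending only on the data, such that:
\begin{itemize}
\item[(a)] From each $v\in V$ there is a path leaving $B(v,r_P/20)$ on which $u\ge u(v)$, and another on which $u\le u(v)$.
\item[(b)] $\nu_P(B(x,t))\lesssim\omega(x,3t)^n$ for $x\in X$ and $t\ge4\delta$.
\item[(c)] $\omega(x,\theta t)\le\frac12\omega(x,t)$ for $x\in X$ and $\delta/\theta\le t\le r_P$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The component of $\{u\ge u(v)\}$ containing $v$ meets $E_P$. Otherwise $u(v)>0$, and lowering $u$ slightly on this component would reduce the energy. So the component has diameter greater than $r_P/10$. The other case is symmetric.

(b) If $B(x,3t)$ meets both $E_P$ and $F_P$, use \eqref{mass}. By symmetry, assume that it misses $E_P$. Let $a$ and $b$ be the minimum and maximum of $u$ on $V\cap B(x,3t)$. Put $g=b-(b-a)\ph$, with $\ph$ as in \eqref{cut} for $B(x,t)$. Let $e(f)$ be the sum of $|f(v)-f(w)|^n$ over the edges in $B(x,3t)$. Replacing $u$ by $\min(u,g)$ on $B(x,3t)$ respects the constraints and affects only these edges, so $e(u)\le e(\min(u,g))$. Convexity gives, edge by edge,
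$$
e(\min(u,g))+e(\max(u,g))\le e(u)+e(g).
$$
Hence $e(\max(u,g))\le e(g)\lesssim(b-a)^n$. Finally, $\max(u,g)=u$ on $V\cap B(x,t+2\delta)$.

(c) Let $\theta<1/60$. By (a) there are two paths from $B(x,\theta t)$ that leave $B(x,t/30)$, such that the values of $u$ on one exceed those on the other by at least $\omega(x,\theta t)$. Let $M\ge100$ and $M\theta t\le s\le t/(3M)$. The two paths have subpaths $E,F$ in $B(x,3s)\setminus B(x,s)$ of diameter at least $s$, and $\Mod(E,F)\gtrsim1$ by Lemma \ref{loewner}. By \eqref{log} we can fix $M$, depending only on the data, so that the joining paths inside $B(x,Ms)\setminus B(x,s/M)$ still have modulus $\gtrsim1$. The $\nu_P$-measure of this annulus is therefore $\gtrsim\omega(x,\theta t)^n$. For small $\theta$ we can choose $\gtrsim\log(1/\theta)$ disjoint annuli of this kind, so
$$
\log(1/\theta)\,\omega(x,\theta t)^n\lesssim\nu_P(B(x,t/3))\lesssim\omega(x,t)^n.
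$$
Now choose $\theta$ small.
\end{proof}

For $100\delta\le t\le1/8$ define the \emph{width}
$$
W_\nu(x,t)=\min\{\ell_\nu(\gamma)^n:\ \gamma\cap B(x,t)\ne\emptyset,\ \diam\gamma\ge t/10\}.
$$
By passing to subpaths, it suffices to consider $\gamma\subset B(x,2t)$. The width is monotone and homogeneous of degree one in $\nu$. The reverse Minkowski inequality with exponent $1/n$ gives
\begin{equation}\label{super}
W_{\nu+\nu'}\ge W_\nu+W_{\nu'}.
\end{equation}

Put $\Lambda=30\la$ and $\Lambda_1=50\la\Lambda$. There is $A\ge2$, depending only on the data, such that
\begin{equation}\label{A}
\omega(x,\Lambda r)\le\frac A2\max\{\omega(y,r/2):y\in B(x,5\la\Lambda r)\},\qquad r\ge100\delta.
\end{equation}
To see this, join two vertices of $B(x,\Lambda r)$ by \eqref{curve} and use the balls of radius $r/2$ centered on an $r/8$-net of the curve.

In the next lemma we choose dyadic constants $\e<1/100$ and $L=128/\e$. For $x\in X$ and dyadic $r\in[L\delta,1/8]$, let
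$$
\widehat\nu_{x,r}=\sum\{\nu_Q:\ Q\in\cP,\ r_Q=\e r,\ z_Q\in B(x,\Lambda r)\}.
$$
A path in the definition of $W(x,r)$ meets one of these balls $Q$ and leaves $2Q$. Hence
\begin{equation}\label{hat}
W_{\widehat\nu_{x,r}}(x,r)\ge1.
\end{equation}
The following lemma is the main step. It shows that adding $\widehat\nu_{x,r}$ to $\nu_P$ also produces width at almost all smaller scales, near a definite part of the energy.

\begin{lemma}\label{key}
There are $\e$, $c_0>0$ and $N_0\ge1$, depending only on the data, with the following property. Let $r\in[L\delta,r_P]$ be dyadic and $s=\omega(x,r)>0$. Suppose that $r=L\delta$ or $\omega(x,\Lambda r)\le As$. Put $\tau=\nu_P+s^n\widehat\nu_{x,r}$. Then there is $E\subset V\cap B(x,\Lambda r)$ with $\nu_P(E)\ge c_0s^n$ such that, for each $v\in E$, all but at most $N_0$ dyadic $t\in[L\delta,r]$ satisfy
\begin{equation}\label{good}
W_\tau(y,t)\ge c_0\,\nu_P(B(y,t))\quad\text{for all }y\in B(v,\Lambda_1t).
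\end{equation}
\end{lemma}

\begin{proof}
Let $v_-$ and $v_+$ minimize and maximize $u$ on $V\cap B(x,r)$. Join them by a curve $\beta\subset B(x,5\la r)$. If $r=L\delta$, take $E=V\cap B(x,\Lambda r)$. This set has boundedly many vertices and contains a path from $v_-$ to $v_+$, so $\nu_P(E)\gtrsim s^n$. There is only one scale $t$, and we are done. From now on assume $\omega(x,\Lambda r)\le As$.

\vskip5pt
\emph{Step 1: a map with large image.} Fix $k\ge1$ with $2^{-k}A\le1/4$, and then a dyadic $\e<1/100$ with $\e\le\e_1\theta^k/2$. Lemma \ref{potential}(c) gives $\omega(v_\pm,\theta^kr)\le s/4$. Apply \eqref{vol} to $u/s$, with $h\equiv\theta^kr/2$, $b-a=1/2$, and the cutoffs $u_Q$ of those $Q\in\cP$ of radius $\e r$ that meet $T\subset B(x,6\la r)$. There are boundedly many terms. So for some of these balls $Q_2,\dots,Q_n$, the map
$$
f=(f_1,\dots,f_n)=(u/s,u_{Q_2},\dots,u_{Q_n})
$$
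satisfies $|f(T)|\ge c_1$, where $c_1>0$ depends only on the data.

We use the maximum norm in $\R^n$. Put $g=\max_i|\nabla f_i|$ and $V'=V\cap B(x,10\la r)$. Then $s^ng^n\le\tau$ at every vertex. Moreover $\sum_{V'}g^n\lesssim1$, by \eqref{mass}, Lemma \ref{potential}(b) and our assumption.

\vskip5pt
\emph{Step 2: the set $E$.} Let $R_w$ be the open cube with center $f(w)$ and radius $g(w)$, and let $N=\sum_{w\in V'}\chi_{R_w}$. Then $\int N\lesssim1$. Let $G\subset\R^n$ be the closed set on which the centered maximal function of $N$ over cubes is at most $K$. By the weak type inequality we can fix $K$, depending only on the data, so that $|\R^n\setminus G|\le c_1/4$. Since the cubes $R_w$ are open, $N\le K$ everywhere on $G$.

Let $\alpha\in(0,1/100)$ be a constant to be chosen in Step 3. Say that $p\in G$ has a \emph{gap} at the dyadic scale $\sigma$ if some $p'$ satisfies $|p'-p|<2\sigma$ and $\dist(p',G)>\alpha\sigma$. The set $G_\sigma$ of such $p$ is relatively open in $G$. Take a $5\sigma$-net of $G_\sigma$. The open cubes of radius $\alpha\sigma/2$ about the associated points $p'$ are disjoint and lie in
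$$
H_\sigma=\{\alpha\sigma/2<\dist(\cdot,G)\le3\sigma\}.
$$
Hence $|G_\sigma|\lesssim\alpha^{-n}|H_\sigma|$, and
$$
\sum_\sigma|G_\sigma|\lesssim\alpha^{-n}\log(1/\alpha)\,|\R^n\setminus G|.
$$
So there is $N_1$, depending on $\alpha$ and the data, such that the set $G'$ of points of $G$ with at most $N_1$ gaps satisfies $|\R^n\setminus G'|\le c_1/2$. Define
$$
E=\{v\in V:\ f(U_v\cap T)\cap G'\ne\emptyset\}\subset B(x,7\la r).
$$
By \eqref{cell}, H\"older's inequality and \eqref{mass},
$$
\frac{c_1}2\le\sum_{v\in E}|f(U_v)|\le2^n\sum_{v\in E}\prod_{i=1}^n|\nabla f_i|(v)\lesssim\frac{\nu_P(E)^{1/n}}s.
$$

\vskip5pt
\emph{Step 3: paths are not collapsed.} Fix $v\in E$ and $p_0\in f(U_v)\cap G'$. Put $\Lambda_2=\Lambda_1+3$. We consider only dyadic $t\ge L\delta$ with $M\delta\le t\le r/M$, where $M\ge\max\{1/\theta,100\Lambda_2/\e\}$ will be chosen depending on the data. This excludes boundedly many scales. Let
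$$
\Delta(t)=\diam f(V\cap B(v,\Lambda_2t)).
$$
For $y\in B(v,\Lambda_1t)$, Lemma \ref{potential}(b) gives
\begin{equation}\label{Delta}
\nu_P(B(y,t))\lesssim s^n\Delta(t)^n.
\end{equation}
So we may assume $\Delta(t)>0$. Let $\sigma=\sigma(t)$ be dyadic with $\sigma\le\Delta(t)<2\sigma$. Lemma \ref{potential}(c), applied to each coordinate, gives $\Delta(\theta t)\le\Delta(t)/2$. Thus each value of $\sigma$ arises from boundedly many $t$. After excluding at most $CN_1$ further scales, we may assume that $p_0$ has no gap at $\sigma$.

We claim that every path $\gamma\subset B(v,\Lambda_2t)$ with $\diam\gamma\ge t/10$ satisfies $\diam f(\gamma)>\alpha\sigma$. This gives $\ell_\tau(\gamma)\ge s\sum_\gamma g\ge s\alpha\Delta(t)/2$, which together with \eqref{Delta} proves \eqref{good}.

Suppose that $\diam f(\gamma)\le\alpha\sigma$. The point $p_0$ is a convex combination of values of $f$ on $V\cap B(v,\Lambda_2t)$, so $|f-p_0|<2\sigma$ on $\gamma$. Since there is no gap, some $p\in G$ satisfies $|f-p|\le2\alpha\sigma$ on $\gamma$. On the other hand, $|f_i-p_i|\ge\sigma/2$ for some $i$ at some vertex of $B(v,\Lambda_2t)$. By Lemma \ref{potential}(a), this inequality persists along a path leaving $B(v,4\Lambda_2t)$. Take a subpath $F$ of diameter at least $t$ in $B(v,4\Lambda_2t)\setminus B(v,2\Lambda_2t)$. Lemma \ref{loewner} gives $\Mod(\gamma,F)\ge c_2$, with $c_2>0$ independent of $\alpha$ and $M$.

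We now bound this modulus from above. Put $m(w)=\max\{|f(w)-p|,2\alpha\sigma\}$. If $w\in V'$ and $g(w)>m(w)$, then $p\in R_w$. There are at most $K$ such vertices. Every path from $\gamma$ to $F$ has diameter at least $t$, and $V\cap B(v,r)\subset V'$. By \eqref{log}, the paths that visit one of these vertices or leave $V'$ have modulus $\lesssim(K+1)(\log(M/\Lambda_2))^{1-n}$.

For the other paths, use the measure $\xi$ with $\xi(w)=(g(w)/m(w))^n$ if $w\in V'$ and $g(w)\le m(w)<\sigma/2$, and $\xi(w)=0$ otherwise. Along an edge starting at $w$, the function $\log m$ increases by at most $g(w)/m(w)$. Following a path from $\gamma$ until $m$ first reaches $\sigma/2$, we see that its $\xi$-length is at least $\log(1/(4\alpha))$. If $\xi(w)>0$ and $a\le m(w)<2a$, then $R_w$ lies in the cube of radius $4a$ about $p$. Since $p\in G$, these vertices satisfy $\sum(2g(w))^n\le K(8a)^n$, so their total $\xi$-mass is at most $4^nK$. Summing over dyadic $a$ gives $\xi(V)\lesssim K\log(1/\alpha)$. Altogether,
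$$
c_2\lesssim(K+1)\big(\log(M/\Lambda_2)\big)^{1-n}+K\big(\log(1/\alpha)\big)^{1-n}.
$$
Since $n\ge2$, this is false once $\alpha$ is small and $M$ is large, in terms of the data.
\end{proof}

\section{Proof of Proposition \ref{estimate}(b)}\label{sec:proof}

We first repair a single measure $\nu_P$ at all smaller scales. This is a stopping time construction with a Carleson packing estimate, in which a ball may be repaired in fractions by several earlier balls. Call $P,Q\in\cP$ \emph{adjacent} if they intersect and $1/2\le r_P/r_Q\le2$. For $B\in\cP$ write $W_\nu(B)=W_\nu(z_B,r_B)$.

\begin{lemma}\label{repair}
There are numbers $k(P,Q)\ge0$, $P,Q\in\cP$, and a constant $C_1$ depending only on the data, such that:
\begin{itemize}
\item[(a)] The measure $\nu'_P=\nu_P+\sum_Qk(P,Q)\nu_Q$ satisfies $W_{\nu_P'}(B)\gtrsim\nu_P(B)$ for all $B\in\cP$ with $L\delta\le r_B\le r_P/4$.
\item[(b)] For all $x\in X$ and $s,h>0$,
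$$
\sum\{k(P,Q):\ r_Q\le h,\ z_Q\in B(x,s)\}\lesssim\nu_P(B(x,s+C_1h)).
$$
\item[(c)] $k(P,Q)\ge1$ if $P$ and $Q$ are adjacent.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $P$, and consider the balls $B$ in (a) with $\nu_P(B)>0$. To each we assign a ball to which Lemma \ref{key} applies. Start with $(x,r)=(z_B,4r_B)$. As long as $r>L\delta$ and $\omega(x,\Lambda r)>A\omega(x,r)$, use \eqref{A} to replace $(x,r)$ by $(y,r/2)$, where $d(x,y)<5\la\Lambda r$ and $\omega(y,r/2)\ge2\omega(x,r)$. Let $(x_B^*,r_B^*)$ be the final pair. Let $s_B$, $\tau_B$ and $E_B$ be the corresponding objects in Lemma \ref{key}, and put $\kappa_B=\nu_P(B)/s_B^n$. Since $s_B\ge(4r_B/r_B^*)\omega(z_B,4r_B)$, Lemma \ref{potential}(b) and Lemma \ref{key} give
\begin{equation}\label{kappa}
\kappa_B\lesssim r_B^*/r_B\le4,\qquad\nu_P(B)\lesssim\kappa_B\nu_P(E_B).
\end{equation}
Summing the displacements, we also get
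\begin{equation}\label{where}
E_B\subset B(x_B^*,\Lambda r_B^*)\subset\Lambda_1B.
\end{equation}

Say that $B$ \emph{serves} $B'$ if $W_{\tau_B}(B')\ge c_0\nu_P(B')$. Go through the balls in order of nonincreasing radius. \emph{Select} $B'$ if the sum of $\kappa_B$ over the previously selected balls $B$ that serve $B'$ is less than $1$. We claim that
\begin{equation}\label{sparse}
\sum_{B\text{ selected}}\kappa_B\chi_{E_B}\lesssim1.
\end{equation}
Fix $v\in V$. List the selected balls with $v\in E_B$ as $B_1,\dots,B_l$, in order of selection, and abbreviate their parameters to $r_i,r_i^*,\kappa_i$. Let $S=\sum\kappa_i$. By \eqref{where}, each radius occurs boundedly often. Every pair $i<j$ is of at least one of three types.
\begin{itemize}
\item $B_i$ serves $B_j$. For fixed $j$, the sum of these $\kappa_i$ is less than $1$.
\item $r_j>r_i^*$. Then $\kappa_i\lesssim r_j/r_i$ and $r_i\ge r_j$. For fixed $j$, the sum of these $\kappa_i$ is bounded.
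\item $r_j\le r_i^*$ and $B_i$ does not serve $B_j$. By \eqref{where}, $r_j$ is then one of the $N_0$ exceptional scales of $v\in E_{B_i}$ in Lemma \ref{key}. For fixed $i$, the sum of these $\kappa_j$ is bounded.
\end{itemize}
Therefore $S^2=\sum\kappa_i^2+2\sum_{i<j}\kappa_i\kappa_j\lesssim S$, which proves \eqref{sparse}.

Define $k(P,Q)$ as the coefficient of $\nu_Q$ in
\begin{equation}\label{coeff}
\sum_{B\text{ selected}}\nu_P(B)\big(\widehat\nu_{z_B,r_B}+\widehat\nu_{x_B^*,r_B^*}\big)+\sum_{Q\text{ adjacent to }P}\nu_Q.
\end{equation}
Then (c) holds, and (a) holds for selected balls by \eqref{hat}. If $B'$ is not selected, there is a family of selected balls serving $B'$ with $1\le\sum\kappa_B\lesssim1$. For this family,
$$
\sum\kappa_B\tau_B=\Big(\sum\kappa_B\Big)\nu_P+\sum\nu_P(B)\widehat\nu_{x_B^*,r_B^*}\lesssim\nu'_P,
$$
and (a) follows from \eqref{super}.

Each selected $B$ contributes boundedly many terms $\nu_P(B)\nu_Q$ to \eqref{coeff}. For each of them $E_B\subset B(z_Q,C_1r_Q)$ with $C_1=2\Lambda_1/\e$, by \eqref{where}. By \eqref{kappa} and \eqref{sparse}, their contribution to the sum in (b) is at most a constant times
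$$
\sum_{\substack{B\text{ selected}\\E_B\subset B(x,s+C_1h)}}\kappa_B\nu_P(E_B)\lesssim\nu_P(B(x,s+C_1h)).
$$
There are boundedly many $Q$ adjacent to $P$, and they satisfy $2P\subset7Q$. Their contribution is controlled by \eqref{mass}.
\end{proof}

The added measures need to be repaired in turn. We do this by summing a geometric series, as in the Rubio de Francia algorithm.

\begin{lemma}\label{fixed}
There is a probability measure $\nu$ on $V$ such that $\nu(\frac12B)\lesssim W_\nu(B)$ for all $B\in\cP$ with $r_B\ge L\delta$.
\end{lemma}

\begin{proof}
Fix $P_0\in\cP$ of radius $1/8$. By Lemma \ref{repair}(b) and \eqref{mass}, $\sum_Qk(P,Q)\lesssim1$. For small $\eta\in(0,1)$, the Neumann series therefore gives $b\colon\cP\to[0,\infty)$ with
$$
b(Q)=\chi_{\{P_0\}}(Q)+\eta\sum_Pb(P)k(P,Q).
$$
Put $\nu=\sum_Pb(P)\nu_P$. This measure is nonzero, and we may normalize it at the end.

Fix $B=B(x,t)\in\cP$ with $t\ge L\delta$, and let $t/2\le s\le t$ and $0<h<t$. We split $\nu(B(x,s))$ according to the size of $r_P$.

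\emph{Small radii.} By \eqref{mass}, the equation for $b$, and Lemma \ref{repair}(b), the balls of radius at most $h$ contribute at most
$$
C\sum\{b(Q):\ r_Q\le h,\ z_Q\in B(x,s+2h)\}\le C'\eta\,\nu(B(x,s+C_2h)),
$$
where $C_2=C_1+2$ and $C'$ is independent of $\eta$. We now fix $\eta$, depending only on the data, so that also $C'\eta\le1/2$.

\emph{Large radii.} We have $\sum_Pb(P)\nu_P'\le(1+1/\eta)\nu$. By Lemma \ref{repair}(a) and \eqref{super},
$$
\sum_{r_P\ge4t}b(P)\nu_P(B)\lesssim W_\nu(B).
$$

\emph{Intermediate radii.} Suppose that $h<r_P<4t$ and $\nu_P(B)>0$. Then $z_P\in9B$. We can join $P$ to any $Q$ occurring in $\widehat\nu_{x,t}$ by a sequence of at most $J=C+\log_2(t/h)$ steps between adjacent balls: first change the radius to $\e t$ through balls containing $z_P$, and then move along a curve given by \eqref{curve}. Lemma \ref{repair}(c) gives $b(Q)\ge\eta^Jb(P)$. Hence $\nu\ge\eta^Jb(P)\widehat\nu_{x,t}$, and $b(P)\le\eta^{-J}W_\nu(B)$ by \eqref{hat}. Since $X$ is doubling, the number of such $P$ is at most $C(t/h)^C$.

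Combining the three cases, we find an exponent $a$, depending only on the data, such that
$$
\nu(B(x,s))\le C(t/h)^aW_\nu(B)+\tfrac12\nu(B(x,s+C_2h)).
$$
Iterate this with $s_1=t/2$, $h_j=t/(4C_2j^2)$ and $s_{j+1}=s_j+C_2h_j<t$. As $\nu$ is finite, the remainder tends to zero, and
\[
\nu(\tfrac12B)\lesssim\sum_{j\ge1}2^{-j}j^{2a}\,W_\nu(B)\lesssim W_\nu(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}\textup{(b)}]
Take $\nu$ from Lemma \ref{fixed}. Let $y\in X$, let $t\in[L\delta,1/8]$ be dyadic, and choose $x\in Z_t$ with $d(x,y)<t/10$. There are paths $E\subset B(y,t/20)$ and $F\subset B(y,t/2)\setminus B(y,t/5)$ of diameter at least $t/50$. Every path joining them has a subpath in $B(y,t/5)$ of diameter at least $t/10$. Lemmas \ref{fixed} and \ref{loewner} thus give
\begin{equation}\label{final}
\nu(B(y,2t/5))\lesssim W_\nu(x,t)\lesssim\nu(B(y,t/5)).
\end{equation}
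This proves the doubling inequality for radii between $L\delta$ and $1/80$. Since $X$ is connected and doubling, all balls of radius $1/80$ then have measure $\gtrsim1$, which settles the larger radii.

If $d(v,w)\ge16L\delta$, apply \eqref{final} with $y=v$ and $d(v,w)/16<t\le d(v,w)/8$. Together with doubling, it gives
\[
d_\nu(v,w)^n\ge W_\nu(x,t)\gtrsim\nu(B(v,d(v,w))).\qedhere
\]
\end{proof}

\section{Concluding remarks}

For spheres of dimension greater than two, condition (i) cannot in general be improved to quasisymmetric equivalence with $\Ss^n$. Semmes \cite{Se2} constructed $3$-regular, linearly locally contractible three-spheres that are not equivalent to $\Ss^3$. The next two lemmas show that we can neither omit the doubling assumption on $X$ nor let the sequence of covers in (iv) depend on the ball.

\begin{lemma}
For each $n\ge2$ there is a linearly locally contractible metric $n$-sphere that satisfies \textup{(iv)} but not \textup{(i)}.
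\end{lemma}

\begin{proof}
Compose the angular metric on $\Ss^n$ with the concave function $\psi(t)=1/\log(100/t)$. Balls are still spherical caps, so the space is linearly locally contractible. Since $\psi^{-1}(2r)\ge2\psi^{-1}(r)$, it inherits (iv) from the round sphere. But $\psi^{-1}(2r)/\psi^{-1}(r)\to\infty$ as $r\to0$. So the space is not doubling, and (i) fails.
\end{proof}

\begin{lemma}
Theorem \ref{mainthm} becomes false if $\limsup$ is replaced by $\liminf$ in \textup{(iv)}.
\end{lemma}

\begin{proof}
Choose integer sequences $a_1(j),a_2(j)$, starting at $a_i(0)=0$ and with increments in $\{1,2\}$, such that $g=a_1-a_2$ takes every integer value infinitely often. Let $\psi_i$ be piecewise linear with $\psi_i(2^{-a_i(j)})=2^{-j}$ and $\psi_i(0)=0$. Then $\psi_i(t)/t$ is nonincreasing, so $\max_i\psi_i(|x_i-y_i|)$ is a metric on $\R^2/\Z^2$. A small ball $B$ of radius about $2^{-k}$ is a rectangle with sides comparable to $2^{-a_1(k)}$ and $2^{-a_2(k)}$. The space is doubling and linearly locally contractible.

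Let $\cU_j$ be the grid of $2^{-a_1(j)}\times2^{-a_2(j)}$ rectangles. For large $j$,
$$
\md_2(B,X\setminus2B;\cU_j)\approx2^{|g(j)-g(k)|}.
$$
A constant weight on the rectangles meeting $2B$ gives the upper bound, and parallel rows or columns give the lower bound. Thus the lower limit is bounded uniformly in $B$, while the upper limit is infinite for small $B$. The proof of (iii)$\Rightarrow$(iv) applies to these grids in place of the cells. So (iii) fails, and hence so does (i).
\end{proof}

Our proof depends on the equality between the exponent of the modulus and the dimension of $X$, since Lemma \ref{key} compares energy with volume in $\R^n$. It gives no information on the following question.

\begin{question}
Suppose that a linearly locally contractible closed $n$-manifold is doubling and has the combinatorial Loewner property \cite{BoK} with exponent $Q>n$. Must it be quasisymmetrically equivalent to an Ahlfors $Q$-regular space?
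\end{question}

\end{document}
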